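\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\Dom}{\operatorname{Dom}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\keywords{Master equation, fractional heat operator, extension problem, strong unique
continuation, Carleman estimate, moment problem, fractional Calder\'on problem}
\subjclass[2020]{Primary: 35R11, 35B60. Secondary: 35R09, 35R30, 44A60}

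\begin{document}

\title[Unique continuation with critical potentials]{Unique continuation for fractional
nonlocal\\ parabolic equations with scaling critical potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove strong unique continuation for the space-time nonlocal inequality
$$\big|\big(\partial_t-\dive(A(t,x)\nabla)\big)^su\big|\le|V||u|,\qquad 0<s<1,$$
where $A$ is smooth and $V$ lies in a scaling critical space $L^a_tL^b_x$,
$\frac1a+\frac n{2b}=s$. At every point, either $u$ vanishes in the whole past or its blow-ups
are nonzero homogeneous polynomials of a fixed degree. Unique continuation from sets of positive
measure follows. The condition on the exponents is sharp. Earlier results for the fractional heat
operator required a differentiable potential. For fractional elliptic operators we obtain unique
continuation from sets of positive measure for $V\in L^{n/(2s)}$, which removes both the
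boundedness of $V$ and the restriction $s\ge1/4$ from the known theorem. As an application, a
critical potential is determined by one exterior measurement. The proof combines an exact summation
of the boundary values of Laguerre expansions with the Stieltjes moment problem.
\end{abstract}

\maketitle

\section{Introduction}

This paper studies how solutions $u=u(t,x)$ to the space-time nonlocal inequality
\begin{equation}\label{ineq}
|\HH^su|\le|V||u|,\qquad\HH=\partial_t-\dive(A(t,x)\nabla),\quad0<s<1,
\end{equation}
can vanish when the potential $V$ has no regularity.

For $A=I$ the operator is the fractional heat operator $H^s=(\partial_t-\Delta)^s$, the model for
the master equations of continuous time random walks. Its extension problem was found by Stinga
and Torrea \cite{ST} and by Nystr\"om and Sande \cite{NS}. It has since been studied in connection
with obstacle problems \cite{ACM}, inverse problems \cite{LLR} and superlinear equations
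\cite{GOX,SWWY}. Stinga and Torrea also proved an Almgren-type frequency formula and named unique
continuation as one of its uses. They proposed, in addition, to develop the theory for coefficients
that depend on $t$ and $x$.

In the local case $s=1$, strong unique continuation holds down to the scaling critical class of
potentials. For elliptic equations and $V\in L^{n/2}$ this is the theorem of Jerison and Kenig
\cite{JK}, extended to smooth variable coefficients by Sogge \cite{So}. For parabolic equations see
Escauriaza \cite{E}, Escauriaza--Vega \cite{EV}, Koch--Tataru \cite{KT} and Jeong--Lee--Ryu \cite{JLR}.

Much less is known for $0<s<1$. Banerjee and Garofalo \cite{BG} proved strong unique continuation
for global solutions to $H^su=Vu$, and Arya, Banerjee, Danielli and Garofalo \cite{ABDG} treated
local solutions. Both papers take $V\in C^1$ if $s\ge1/2$ and $V\in C^2$ if $s<1/2$. Felli, Primo
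and Siclari \cite{FPS} allow a Hardy potential with a differentiable perturbation. As far as we know,
the case of a merely bounded potential has remained open for every $s$. Here we settle it, together
with the critical case, and we allow time dependent coefficients.

We first fix the setting. The matrix $A$ is real, symmetric and uniformly elliptic on $\R^{n+1}$,
$n\ge1$, and its derivatives of all orders are bounded. Solutions take values in $\C^d$, so weakly
coupled systems are included. For $z=(t,x)$ we write $|z|=\max\{|t|^{1/2},|x|\}$ and
$$Q_r(z_0)=(t_0-r^2,t_0)\times B_r(x_0),\qquad Q_r=Q_r(0).$$
Let $K(z,z')$ be the fundamental solution of $\HH$, which vanishes for $t\le t'$. The semigroup and
the fractional powers of $\HH$ are
$$e^{-\tau\HH}u(z)=\int_{\R^n}K(z,(t-\tau,x'))u(t-\tau,x')\,dx',\qquad
\HH^su=\frac1{\Gamma(-s)}\int_0^\infty\big(e^{-\tau\HH}u-u\big)\frac{d\tau}{\tau^{1+s}}.$$
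We always assume that
\begin{equation}\label{tail}
\int_{\R^{n+1}}\frac{|u(z)|}{(1+|z|)^{n+2+2s}}\,dz<\infty.
\end{equation}
By the Gaussian bounds for $K$ \cite{Ar}, the extension
\begin{equation}\label{ext}
U(z,y)=\frac{y^{2s}}{4^s\Gamma(s)}\int_0^\infty e^{-y^2/(4\tau)}e^{-\tau\HH}u(z)\,
\frac{d\tau}{\tau^{1+s}},\qquad y>0,
\end{equation}
is well defined, and $U(\cdot,y)\to u$ in $L^1_{\rm loc}$ as $y\to0^+$. We put $X=(x,y)$ and
$d\m=y^{1-2s}\,dX\,dt$. Throughout, $a,b,p,q$ are exponents with
\begin{equation}\label{exponents}
1<a,b\le\infty,\qquad\frac1a+\frac n{2b}=s,\qquad
\frac1p=\frac12-\frac1{2a},\qquad\frac1q=\frac12-\frac1{2b}.
\end{equation}
The second relation says that the norm of $L^a_tL^b_x$ is invariant under the scaling
$V\mapsto r^{2s}V(r^2t,rx)$ of \eqref{ineq}.

\begin{defn}[Solutions and potentials]\label{defn}
Let $Q=Q_r(z_0)$ and $f\in L^{p'}_tL^{q'}_x(Q)$. We say that $\HH^su=f$ in $Q$ if
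$U,\nabla_XU\in L^2(Q\times(0,r),\m)$ and, for every $\Phi\in C_c^\infty(Q\times[0,r))$,
\begin{equation}\label{weak}
\int\big(-U\Phi_t+A\nabla_xU\cdot\nabla_x\Phi+U_y\Phi_y\big)\,d\m
=\frac{2\Gamma(1-s)}{4^s\Gamma(s)}\int_Qf\,\Phi(z,0)\,dz.
\end{equation}
The equation holds in an open set if it holds in every cylinder whose closure lies in that set.
A potential $V$ is \emph{admissible at $z_0$} if
$\|V\|_{L^a_tL^b_x(Q_r(z_0))}\to0$ as $r\to0^+$.
\end{defn}

\begin{rem}[What the definition covers]\label{rem:defn}
Identity \eqref{weak} is the weak form of the extension theorem. It holds with $f=\HH^su$ when
$u\in\Dom(\HH^s)$; see \cite{NS,ST} for $A=I$ and \cite{BDS,LN} for variable coefficients. For
$A=I$ it also holds for solutions in the energy space \cite{LLR}. That space is contained in
$L^p_tL^q_x$, so $Vu\in L^{p'}_tL^{q'}_x$ whenever $V\in L^a_tL^b_x$. If $a<\infty$, every
$V\in L^a_tL^b_x$ is admissible at all points. This includes $V\in L^{(n+2)/(2s)}_{\rm loc}(\R^{n+1})$,
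and hence all bounded potentials. If $n>2s$, every time independent $V\in L^{n/(2s)}_{\rm loc}(\R^n)$
is admissible, with $a=\infty$.
\end{rem}

A polynomial $P(t,x)$ is called homogeneous of degree $k$ if $P(r^2t,rx)=r^kP(t,x)$. Our main result
is the following.

\begin{thm}[Local behavior of solutions]\label{thm:main}
Let $0<s<1$ and let $V$ be admissible at $z_0$. Suppose that $\HH^su=f$ and $|f|\le|V||u|$ in some
cylinder $Q_{r_0}(z_0)$. Let $c_r$ be the average of $|u|$ over $(t_0-r^2,t_0-r^2/2)\times B_r(x_0)$.
Then exactly one of the following holds.
\begin{enumerate}[$(1)$]
\item $u=0$ a.e. in $(-\infty,t_0)\times\R^n$.
\item There is an integer $k\ge0$ such that $c_r>0$ for small $r$, and every sequence $r\to0^+$ has a
subsequence along which
$$c_r^{-1}u(t_0+r^2t,x_0+rx)\longrightarrow P(t,x)\quad\hbox{in}~L^1_{\rm loc}(\{t<0\}),$$
where $P$ is a nonzero homogeneous polynomial of degree $k$. Moreover, $c_{2r}/c_r\to2^k$ and
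$c_r=r^{k+o(1)}$ as $r\to0^+$.
\end{enumerate}
\end{thm}

Alternative (2) is the information that one usually extracts from a frequency formula. Alternative
(1) is a nonlocal effect, because the equation is assumed only near $z_0$. We denote by
$$t_*=\sup\{T:u=0~\hbox{a.e. in}~(-\infty,T)\times\R^n\}\in[-\infty,\infty]$$
the time at which $u$ starts.

\begin{cor}[Strong unique continuation -- Sets of positive measure]\label{cor:ucp}
Let $\Omega\subset\R^{n+1}$ be open and let $V$ be admissible at every point of $\Omega$. Suppose that
$\HH^su=f$ and $|f|\le|V||u|$ in $\Omega$.
\begin{enumerate}[$(1)$]
\item If $z_0\in\Omega$ and $\int_{Q_r(z_0)}|u|=O(r^N)$ for every $N$, then $u=0$ a.e. in
$(-\infty,t_0)\times\R^n$.
\item $u\neq0$ a.e. in $\Omega\cap\{t>t_*\}$.
\end{enumerate}
\end{cor}

Next, let us recall the elliptic theory for $(-\Delta)^su=Vu$. Fall and Felli \cite{FF} proved unique
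continuation from points and from sets of positive measure for differentiable potentials, possibly
with a singularity of Hardy type. R\"uland \cite{R} obtained strong unique continuation for bounded
potentials when $s\ge1/4$. Ghosh, R\"uland, Salo and Uhlmann \cite{GRSU} extended this to sets of
positive measure, again for $V\in L^\infty$ and $s\ge1/4$. Seo \cite{Se} reached critical potentials
for solutions that vanish in an open set, by the method of \cite{JK}. The time independent case of
Corollary \ref{cor:ucp} covers critical potentials and all $s$.

\begin{cor}[Fractional elliptic operators]\label{cor:elliptic}
Let $0<s<1$, $L=-\dive(A(x)\nabla)$, and let $D\subset\R^n$ be open. Let
$V\in L^{n/(2s)}_{\rm loc}(D)$ if $n>2s$, and $V\in L^b_{\rm loc}(D)$ for some $b>1$ otherwise.
Suppose that $u\in W^{s,2}(\R^n)$ and that $L^su$ is a function in $D$ with $|L^su|\le|V||u|$.
If $u$ vanishes to infinite order at a point of $D$, or on a subset of $D$ of positive measure, then
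$u\equiv0$ in $\R^n$.
\end{cor}

In the Calder\'on problem for $\HH^s$ one solves $\HH^su=Vu$ in $(0,T)\times D$ with prescribed
exterior values, and measures $\HH^su$ outside $D$. Bounded potentials are determined by infinitely
many such measurements; see Lai--Lin--R\"uland \cite{LLR}, and Banerjee--Senapati \cite{BS} for
$A=A(x)$. Following the scheme of \cite{GRSU}, we deduce that one measurement is enough, even for
critical potentials.

\begin{cor}[One measurement determines the potential]\label{cor:calderon}
Let $D,O\subset\R^n$ be nonempty open sets and let $0\le T'<T$. For $i=1,2$, let $V_i$ be admissible
at every point of $(0,T)\times D$ and let $\HH^su_i=V_iu_i$ there. Suppose that $u_1$ starts at a time
$t_*\le0$, and that
$$u_1-u_2=0,\qquad\HH^s(u_1-u_2)=0,\qquad\hbox{in}~(T',T)\times O.$$
Then $V_1=V_2$ a.e. in $(0,T)\times D$.
\end{cor}

The condition $t_*\le0$ holds as soon as the exterior datum is nontrivial on every interval
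$(0,\varepsilon)$. Our last result shows that the relation between $a$ and $b$ in \eqref{exponents}
cannot be weakened.

\begin{thm}[Sharpness]\label{thm:sharp}
There are smooth bounded complex functions $u_1(t)$ and $u_2(x)$ such that $u=(u_1,u_2)$ vanishes to
infinite order at the origin and, for some $r_0>0$,
$$u\neq0\quad\hbox{and}\quad|H^su|\le C|z|^{-2s}\big|\log|z|\big|^{2s}|u|,\qquad\hbox{in}~Q_{r_0}.$$
Thus Corollary \ref{cor:ucp}$(1)$ fails for $V\in L^a_tL^b_x$ whenever $\frac1a+\frac n{2b}>s$.
Moreover, $|(-\Delta)^su_2|\le C|x|^{-2s}|\log|x||^{2s}|u_2|$ and $u_2\ne0$ for small $x\neq0$. Thus,
for $n>2s$, strong unique continuation fails for scalar elliptic equations with $V\in L^b$,
$b<n/(2s)$.
\end{thm}

\begin{rem}[Regularity of the coefficients]
We use the smoothness of $A$, and we do not reach the Lipschitz class, for which unique continuation
from open sets is proved in \cite{BS} when $A=A(x)$. Some regularity is necessary. Filonov \cite{Fi}
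constructed a compactly supported eigenfunction of an operator $L$ with H\"older coefficients, and
this function is also an eigenfunction of $L^s$.
\end{rem}

We do not use a monotonicity formula, because differentiating the frequency costs a derivative of $V$.
In self-similar variables the extension problem is generated by a Hermite--Laguerre operator with
integer spectrum. We invert it in the gap $(k,k+1)$, as was done for the heat operator in \cite{E,EV}.
Two points are specific to the nonlocal problem.

First, the boundary values of the Laguerre polynomials can be summed exactly, and the sum is a quotient
of Gamma functions. This replaces the trace inequalities of earlier works, whose loss in the Carleman
parameter is the source of the restriction $s\ge1/4$. We obtain an estimate with the critical
exponents, uniform in $k$, for every $s$ (Theorem \ref{thm:carleman}).

Second, we treat $A$ as a perturbation of the identity. This is possible only for $|t|\le k^{-2}$, and
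it shows that a solution which vanishes to infinite order decays like $e^{-c|t|^{-1/2}}$. That is much
less than the decay $e^{-c/|t|}$ of the local theory. It is, however, exactly Hardy's condition
\cite{Ha} for uniqueness in the Stieltjes moment problem, and nonlocality provides the vanishing
moments. A moment argument of this type, for functions that vanish in an open set, appears in the work
of Feizmohammadi, Ghosh, Krupchyk and Uhlmann \cite{FGKU}.

Sections \ref{sec:sobolev} and \ref{sec:carleman} contain the Carleman estimate. The remaining
sections prove the results stated above.

\section{A Sobolev inequality along the Hermite spectrum}\label{sec:sobolev}

This section provides the embedding that produces the critical exponents.

Let $\NN=-2\Delta+\xi\cdot\nabla$ act on $L^2(\gamma_n)$, where $d\gamma_n=e^{-|\xi|^2/4}d\xi$. Its
eigenvalues are $l=0,1,2,\dots$, and the eigenfunctions for $l$ are Hermite polynomials of degree $l$
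and parity $(-1)^l$. In the next proof we express spectral multipliers through the Schr\"odinger group,
as in \cite{JLR}.

\begin{lem}\label{lem:sobolev}
Let $2\le q<\infty$ and suppose that $\delta=n(\frac12-\frac1q)<1$. There is $C=C(n,q)$ such that, for
every $k\in\Z$,
$$\|e^{-|\xi|^2/8}\phi\|_{L^q(\R^n)}\le C\|(1+|\NN-k|)^{\delta/2}\phi\|_{L^2(\gamma_n)}.$$
\end{lem}

\begin{proof}
The case $q=2$ is trivial, so let $q>2$. Multiplication by $e^{-|\xi|^2/8}$ turns $\NN$ into
$\NN'=-2\Delta+|\xi|^2/8-n/2$ on $L^2(\R^n)$. By Mehler's formula, the kernel of the unitary operator
$e^{i\theta\NN'}$ has modulus $C|\sin\theta|^{-n/2}$. By interpolation,
$\|e^{i\theta\NN'}\|_{L^{q'}\to L^q}\le C|\sin\theta|^{-\delta}$. For $R\ge1$ and $l\in\Z$, the Poisson
kernel of the disc gives
$$e^{-|l|/R}=\int_{-\pi}^\pi\Pi_R(\theta)e^{il\theta}\,d\theta,\qquad
0\le\Pi_R(\theta)\le\frac{CR}{1+R^2\theta^2}.$$
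Since $\delta<1$, it follows that
$$\|e^{-|\NN'-k|/R}\|_{L^{q'}\to L^q}\le C\int_{-\pi}^\pi\frac{R\,|\sin\theta|^{-\delta}}{1+R^2\theta^2}
\,d\theta\le CR^\delta.$$
By the $TT^*$ argument, $\|e^{-|\NN'-k|/(2R)}\|_{L^2\to L^q}\le CR^{\delta/2}$. Let $E_j$ be the spectral
projection onto $2^j\le1+|\NN'-k|<2^{j+1}$. Taking $R=2^j$ we get
$\|E_jg\|_{L^q}\le C2^{j\delta/2}\|g\|_{L^2}$.

Choose $q_0<q<q_1$ so close to $q$ that $q_0\ge2$ and the corresponding numbers $\delta_0,\delta_1$ are
less than $1$. The map $(g_j)\mapsto\sum_jE_jg_j$ then satisfies
$$\Big\|\sum_jE_jg_j\Big\|_{L^{q_i}}\le C\sum_j2^{j\delta_i/2}\|g_j\|_{L^2},\qquad i=0,1,$$
uniformly in $k$. As $\delta$ is an affine function of $1/q$, real interpolation with second index $2$
\cite[Theorems 5.3.1 and 5.6.1]{BL} yields
$$\Big\|\sum_jE_jg_j\Big\|_{L^{q,2}}\le C\Big(\sum_j2^{j\delta}\|g_j\|^2_{L^2}\Big)^{1/2}.$$
We take $g_j=E_j(e^{-|\xi|^2/8}\phi)$ and use that $L^{q,2}\subset L^q$.
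\end{proof}

Now let $\phi=\phi(\sigma,\xi)$, $\sigma\in\R$. Denote by $\widehat\phi_l(\omega)$ the Fourier transform in
$\sigma$ of its component in the $l$-th eigenspace of $\NN$. For $k\in\Z$ we set
\begin{equation}\label{nu}
\lambda=k+\tfrac12,\qquad\nu=\frac{l-\lambda-i\omega}2,\qquad
\|\phi\|_\pm^2=\int_\R\sum_{l\ge0}(1+|\nu|)^{\pm s}\|\widehat\phi_l(\omega)\|^2_{L^2(\gamma_n)}\,d\omega.
\end{equation}

\begin{cor}\label{cor:sobolev}
With a constant independent of $k$,
$$\|e^{-|\xi|^2/8}\phi\|_{L^p_\sigma L^q_\xi}\le C\|\phi\|_+,\qquad
\|\phi\|_-\le C\|e^{-|\xi|^2/8}\phi\|_{L^{p'}_\sigma L^{q'}_\xi}.$$
\end{cor}

\begin{proof}
By \eqref{exponents}, $\delta=n/(2b)\le s<1$. We apply Lemma \ref{lem:sobolev} for each $\sigma$. Then we
apply the Sobolev embedding $W^{1/(2a),2}(\R)\subset L^p(\R)$ for functions with values in a Hilbert
space. Since
$$(1+|\omega|)^{1/a}(1+|l-k|)^{\delta}\le C(1+|\nu|)^s,$$
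the first inequality follows. The second one is its dual.
\end{proof}

\section{The Carleman estimate for the extension problem}\label{sec:carleman}

Here we study the constant coefficient extension problem in $\{t<0\}$ with data $\FF=(F,G,g)$, where
$F(t,X)$ and $G(t,X)$ are interior terms and $g(z)$ is a boundary term:
\begin{equation}\label{model}
\int\big(-U\Phi_t+\nabla_XU\cdot\nabla_X\Phi\big)\,d\m
=\int\big(F\Phi-G\cdot\nabla_x\Phi\big)\,d\m+\int g\,\Phi(z,0)\,dz.
\end{equation}
We call $U$ a \emph{localized solution} if $U$ and $\FF$ vanish outside a bounded set,
$U,\nabla_XU,F,G\in L^2(\m)$, $g\in L^{p'}_tL^{q'}_x$, and \eqref{model} holds for all
$\Phi\in C_c^\infty(\{t<0,~y\ge0\})$.

For $k\in\Z$ let $\lambda=k+\frac12$, $\bar k=|k|+1$, $\mu=\frac n2+1-s$, and
$$w_k(t,X)=|t|^{-(\lambda+\mu)/2}e^{-|X|^2/(8|t|)},\qquad
\vartheta_k(t,x)=\min\Big\{1,\frac{1+|x||t|^{-1/2}}{\bar k}\Big\}.$$
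Note that $1/\bar k\le\vartheta_k\le1$. With all norms taken over $t<0$, and $w_k$ evaluated at $y=0$ in
the boundary terms, we define
\begin{align*}
\|U\|_k&=\big\||t|^{-1/2}w_kU\big\|_{L^2(\m)}+\|\vartheta_kw_k\nabla_xU\|_{L^2(\m)}
+\|w_kU(\cdot,0)\|_{L^p_tL^q_x},\\
[\FF]_k&=\big\||t|^{1/2}w_kF\big\|_{L^2(\m)}+\|\vartheta_k^{-1}w_kG\|_{L^2(\m)}
+\|w_kg\|_{L^{p'}_tL^{q'}_x}.
\end{align*}

Let $\Xi=(\xi,\eta)\in\R^n\times(0,\infty)$ and $d\gamma=\eta^{1-2s}e^{-|\Xi|^2/4}d\Xi$. The form
$2\int|\nabla\psi|^2d\gamma$ on $W^{1,2}(\gamma)$ defines the operator
$$\LL=\NN-2\Big(\partial_\eta^2+\frac{1-2s}\eta\partial_\eta\Big)+\eta\,\partial_\eta.$$
Its eigenfunctions are the products $h(\xi)\ell_j(\eta)$, with eigenvalue $l+2j$. Here $\NN h=lh$, and
$\ell_j$ is the Laguerre polynomial $L_j^{(-s)}(\eta^2/4)$, normalized in
$L^2(\eta^{1-2s}e^{-\eta^2/4}d\eta)$. The classical formulas for the norm of $L_j^{(-s)}$ and for its value
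at zero give
\begin{equation}\label{laguerre}
\ell_j(0)^2=\frac{2^{2s-1}}{\Gamma(1-s)}\cdot\frac{\Gamma(j+1-s)}{\Gamma(1-s)\,j!},
\qquad\hbox{so}\qquad0<\ell_j(0)^2\le C(1+j)^{-s}.
\end{equation}
Let $\PP_k$ be the space of functions $|t|^{k/2}\psi(X/|t|^{1/2})$ with $\LL\psi=k\psi$. It is finite
dimensional, and $\PP_k=\{0\}$ for $k<0$. By parity, its elements are homogeneous polynomials of degree
$k$ in $(t,X)$. They are determined by their values on $y=0$, because $\ell_j(0)\ne0$ and Hermite
polynomials of different degrees are orthogonal.

\begin{thm}[Carleman estimate]\label{thm:carleman}
For each $k\in\Z$ there is a linear operator $S_k$, defined on the data with $[\FF]_k<\infty$, with the
following properties.
\begin{enumerate}[$(1)$]
\item $\|S_k\FF\|_k\le C_1[\FF]_k$, where $C_1$ does not depend on $k$.
\item If $U$ is a localized solution with data $\FF$, $[\FF]_k<\infty$ and $|t|^{-1/2}w_kU\in L^2(\m)$,
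then $U=S_k\FF$.
\item If $[\FF]_{k-1}+[\FF]_k<\infty$, then $S_{k-1}\FF-S_k\FF\in\PP_k$.
\end{enumerate}
\end{thm}

The proof rests on three numerical inequalities. Put $\zeta(m)=1$ for $m\le4\bar k$ and $\zeta(m)=m$ for
$m>4\bar k$, and let $\nu$ be as in \eqref{nu}.

\begin{lem}\label{lem:sums}
With a constant that depends only on $s$,
\begin{gather}
\zeta(l+2j)\le C|j+\nu|,\label{sum1}\\
\sum_{j\ge0}\frac{\ell_j(0)^2\,\zeta(l+2j)}{|j+\nu|^2}\le C(1+|\nu|)^{-s},\label{sum2}\\
\bigg|\sum_{j\ge0}\frac{\ell_j(0)^2}{j+\nu}\bigg|\le C(1+|\nu|)^{-s}.\label{sum3}
\end{gather}
\end{lem}

\begin{proof}
Since $\operatorname{Re}\nu\in\frac14+\frac12\Z$, we have $|j+\nu|\ge\frac14$ and
$\sum_j|j+\nu|^{-2}\le C$. If $m=l+2j>4\bar k$, then
\begin{equation}\label{high}
2|j+\nu|=|m-\lambda-i\omega|\ge c(m+|\omega|)\ge c'(1+j+|\nu|).
\end{equation}
This proves \eqref{sum1}. By \eqref{laguerre} and \eqref{high}, the sum in \eqref{sum2} is at most
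$$C\sum_{j\ge0}\frac{(1+j)^{-s}}{|j+\nu|^2}+C\sum_{j\ge0}\frac{(1+j)^{-s}}{1+j+|\nu|}.$$
We split both sums at $j=|\nu|/2$ and find that each part is bounded by $C(1+|\nu|)^{-s}$.

Taking absolute values in \eqref{sum3} would cost a logarithm, so we compute the sum. By the binomial
series, for $\operatorname{Re}\nu>0$,
$$\sum_{j\ge0}\frac{\Gamma(j+1-s)}{\Gamma(1-s)\,j!}\cdot\frac1{j+\nu}
=\int_0^1r^{\nu-1}(1-r)^{s-1}\,dr=\frac{\Gamma(s)\Gamma(\nu)}{\Gamma(\nu+s)}.$$
The series converges locally uniformly away from the poles, so the identity between the outer terms
holds for all $\nu\ne0,-1,-2,\dots$. If $\operatorname{Re}\nu\ge\frac14$, then \eqref{sum3} follows from
Stirling's formula. If $\operatorname{Re}\nu\le-\frac14$, we write
$$\frac{\Gamma(\nu)}{\Gamma(\nu+s)}=\frac{\sin\pi(\nu+s)}{\sin\pi\nu}\cdot
\frac{\Gamma(1-s-\nu)}{\Gamma(1-\nu)}.$$
The first factor is bounded because $\operatorname{Re}\nu\in\frac14+\frac12\Z$, and Stirling's formula
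applies to the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:carleman}]
\emph{Step 1. Self-similar variables.} Let $t=-e^{2\sigma}$, $X=e^\sigma\Xi$, and write
$$v=e^{-\lambda\sigma}U,\qquad\widetilde F=e^{(2-\lambda)\sigma}F,\qquad
\widetilde G=e^{(1-\lambda)\sigma}G,\qquad\widetilde g=e^{(2s-\lambda)\sigma}g,$$
as functions of $(\sigma,\Xi)$. By \eqref{exponents}, $\frac2p+\frac nq=\mu$ and
$\frac2{p'}+\frac n{q'}=\mu+2s$. Therefore, up to numerical factors in each term,
\begin{equation}\label{norms}
\begin{aligned}
\|U\|_k&=\|v\|+\|\vartheta\nabla_\xi v\|+\|e^{-|\xi|^2/8}v|_{\eta=0}\|_{L^p_\sigma L^q_\xi},\\
[\FF]_k&=\|\widetilde F\|+\|\vartheta^{-1}\widetilde G\|
+\|e^{-|\xi|^2/8}\widetilde g\|_{L^{p'}_\sigma L^{q'}_\xi},
\end{aligned}
\end{equation}
where $\|\cdot\|$ is the norm of $L^2(d\sigma\,d\gamma)$ and $\vartheta=\min\{1,(1+|\xi|)/\bar k\}$.

Let $U$ be a localized solution and let $\LL\psi=m\psi$, with $\psi$ real. The function
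$|t|^{-\mu-m/2}(\psi e^{-|\cdot|^2/4})(X/|t|^{1/2})$ solves the adjoint equation with zero Neumann data.
We use it in \eqref{model}, multiplied by a test function of $t$, and find that
$v_\psi=\int v\psi\,d\gamma$ satisfies
\begin{equation}\label{ode}
(m-\lambda-\partial_\sigma)v_\psi
=2\int\Big(\widetilde F\psi-\widetilde G\cdot\big(\nabla_\xi-\tfrac\xi2\big)\psi\Big)\,d\gamma
+2\int\widetilde g\,\psi(\xi,0)\,d\gamma_n
\end{equation}
in the sense of distributions on $\R$. For any data with $[\FF]_k<\infty$, the right hand side lies in
$L^2(\R)+L^{p'}(\R)$. Since $m\neq\lambda$, equation \eqref{ode} has exactly one solution in $L^2(\R)$. We
define $S_k\FF$ as the function with these coefficients. The convergence of its expansion is shown in
Step 3.

Property (2) follows from the uniqueness just mentioned. For (3), the coefficient of
$S_{k-1}\FF-S_k\FF$ along $\psi$ solves $(m-\partial_\sigma)h=0$, so it is a multiple of $e^{m\sigma}$.
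It also belongs to $e^{(k-1/2)\sigma}L^2(\R)+e^{(k+1/2)\sigma}L^2(\R)$. Hence it vanishes unless $m=k$.

\emph{Step 2. The interior norm.} Let $\|v\|_Z=\|\zeta(\LL)^{1/2}v\|$. We claim that
\begin{equation}\label{Z}
\|v\|+\|\vartheta\nabla_\xi v\|+\|\vartheta\xi v\|\le C\|v\|_Z.
\end{equation}
The operators $\partial_{\xi_i}$ and $\xi_i/2-\partial_{\xi_i}$ are the lowering and raising operators of
$\NN$. So $\xi_i$ and $\partial_{\xi_i}$ are bounded relative to $(1+\NN)^{1/2}$, and products of two of
them are bounded relative to $1+\NN$. Write $v=v'+v''$, where $v'$ is the spectral part with
$\LL\le4\bar k$. For $v'$ we use $\vartheta\le(1+|\xi|)/\bar k$ and obtain the bound
$C\bar k^{-1}\|(1+\NN)v'\|\le C\|v'\|$. For $v''$ we use $\vartheta\le1$ and obtain
$C\|(1+\NN)^{1/2}v''\|\le C\|v''\|_Z$. This proves \eqref{Z}.

Let $\Psi$ be the functional given by the first integral in \eqref{ode}. By \eqref{norms}, the dual form
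of \eqref{Z}, and Corollary \ref{cor:sobolev},
\begin{equation}\label{data}
\|\zeta(\LL)^{-1/2}\Psi\|+\|\widetilde g\|_-\le C[\FF]_k.
\end{equation}

\emph{Step 3. The estimate.} Expand $v=\sum_{l,j}v_{l,j}(\sigma,\xi)\ell_j(\eta)$, with $v_{l,j}$ in the
$l$-th eigenspace of $\NN$, and expand $\Psi$ in the same way. After a Fourier transform in $\sigma$,
equation \eqref{ode} reads
$$\widehat v_{l,j}=\frac{\widehat\Psi_{l,j}+\ell_j(0)\,\widehat{\widetilde g}_l}{j+\nu}.$$
Fix $l$ and $\omega$, and let $|\cdot|$ denote the norm of $L^2(\gamma_n)$. By \eqref{sum1} and
\eqref{sum2},
$$\sum_j\zeta(l+2j)|\widehat v_{l,j}|^2\le C\sum_j\frac{|\widehat\Psi_{l,j}|^2}{\zeta(l+2j)}
+C(1+|\nu|)^{-s}\big|\widehat{\widetilde g}_l\big|^2.$$
By the Cauchy--Schwarz inequality and \eqref{sum2} for the terms with $\Psi$, and by \eqref{sum3} for
the terms with $\widetilde g$, the quantity
$$(1+|\nu|)^s\Big|\sum_j\ell_j(0)\,\widehat v_{l,j}\Big|^2$$
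has the same upper bound. We sum in $l$, integrate in $\omega$ and use \eqref{data}. The first bound
gives $\|v\|_Z\le C[\FF]_k$. In particular $v\in L^2(\R;W^{1,2}(\gamma))$, so its trace on $\eta=0$ is
$\sum_{l,j}\ell_j(0)v_{l,j}$. The second bound then gives $\|v|_{\eta=0}\|_+\le C[\FF]_k$. Property (1)
follows from \eqref{norms}, \eqref{Z} and Corollary \ref{cor:sobolev}.
\end{proof}

\section{Points of finite order}\label{sec:finite}

This section and the next one contain the proof of Theorem \ref{thm:main}. We assume its hypotheses,
with $z_0=0$.

\subsection{Normalization}

We change the variable $x$ near the origin to geodesic normal coordinates for the metric
$A(0,x)^{-1}$, and we replace $\Phi$ in \eqref{weak} by $\Phi$ divided by the Jacobian. The principal
matrix becomes $I+E$ with $E=O(|t|+|x|^2)$, and a bounded drift appears. We then make a parabolic
dilation by a small factor. After these changes, $U$ satisfies \eqref{model} in $Q_1\times[0,1)$ with
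data $(\e\cdot\nabla_xU,E\nabla_xU,g)$, where $E$ and $\e$ are smooth, $g\in L^{p'}_tL^{q'}_x(Q_1)$, and
\begin{equation}\label{small}
|E|\le\varepsilon_0|z|^2,\qquad|\e|\le\varepsilon_0,\qquad|g|\le|V||u|,\qquad
\|V\|_{L^a_tL^b_x(Q_1)}\le\varepsilon_0:=\frac1{4(1+C_1)}.
\end{equation}
Here $V$ is a constant multiple of the transformed potential, and it is still admissible at the origin.

Let $0\le\chi(t,X)\le1$ be a smooth cutoff supported in $\{|z|<1,~y<1\}$. We take it equal to $1$ on
$\{|z|\le1/2,~y\le1/2\}$ and independent of $y$ for $y\le1/2$. Then $U^0=\chi U$ is a localized solution
with data
\begin{equation}\label{F0}
\FF=\big(\e\cdot\nabla_xU^0+F',\;E\nabla_xU^0,\;\chi g\big),
\end{equation}
where $F'\in L^2(\m)$ collects the terms with derivatives of $\chi$ and vanishes in
$Q_{1/2}\times(0,1/2)$. Set
$$N_k=\|U^0\|_k\in[0,\infty].$$

For each $k$ and $R>0$, the weight $w_k$ is bounded on the part of the support of $\chi$ that lies
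outside $Q_R\times[0,R)$. Also, by H\"older's inequality,
\begin{equation}\label{holder}
\|w\chi g\|_{L^{p'}_tL^{q'}_x(Q_R)}\le\|V\|_{L^a_tL^b_x(Q_R)}\|wU^0(\cdot,0)\|_{L^p_tL^q_x(Q_R)}
\end{equation}
for any weight $w$ and $R\le1$. Thus $N_k<\infty$ implies $[\FF]_k<\infty$, and then $U^0=S_k\FF$ by
Theorem \ref{thm:carleman}(2). If $k$ is very negative, then $|t|^{-1/2}w_k\le1$ on the support of
$\chi$. In that case $[\FF]_k<\infty$ and Theorem \ref{thm:carleman} gives $N_k<\infty$. Finally,
$N_k<\infty$ implies $N_{k-1}<\infty$. So either there is a smallest integer $k$ with $N_k=\infty$, or all
the $N_k$ are finite.

\subsection{Blow-ups}

\begin{lem}\label{lem:finite}
If $N_{k-1}<\infty$ and $N_k=\infty$, then $k\ge0$ and alternative $(2)$ of Theorem \ref{thm:main} holds.
\end{lem}

\begin{proof}
Constants in this proof may depend on $k$, so the factors $\vartheta_k$ play no role. For $0<r\le1$ let
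$$w^{(r)}=\min\{w_k,r^{-1}w_{k-1}\}.$$
This weight equals $w_k$ for $t\le-r^2$ and $r^{-1}w_{k-1}$ for $t\ge-r^2$. Define $\|\cdot\|_{(r)}$ and
$[\,\cdot\,]_{(r)}$ like $\|\cdot\|_k$ and $[\,\cdot\,]_k$, with $w^{(r)}$ in place of $w_k$ and $1$ in
place of $\vartheta_k$. By hypothesis and monotone convergence,
\begin{equation}\label{blow}
\|U^0\|_{(r)}<\infty,\qquad\|U^0\|_{(r)}\to\infty\quad\hbox{as}~r\to0^+.
\end{equation}

Let $\FF^1$ and $\FF^2$ be the restrictions of $\FF$ to $t\le-r^2$ and to $t>-r^2$. Both
$[\FF^1]_{k-1}$ and $[\FF^1]_k$ are finite. By Theorem \ref{thm:carleman}(3),
$$U^0=S_{k-1}\FF=S_k\FF^1+S_{k-1}\FF^2+P_r,\qquad P_r\in\PP_k.$$
By Theorem \ref{thm:carleman}(1),
$$\|U^0-P_r\|_{(r)}\le C\big([\FF^1]_k+r^{-1}[\FF^2]_{k-1}\big)\le C[\FF]_{(r)}.$$
Fix $R\le1/2$. Inside $Q_R\times[0,R)$ we estimate the data \eqref{F0} by \eqref{small} and
\eqref{holder}. Outside this set we use that $w^{(r)}\le w_k$ is bounded. This gives
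$$[\FF]_{(r)}\le C\big(R+\|V\|_{L^a_tL^b_x(Q_R)}\big)\|U^0\|_{(r)}+C_R,$$
with $C$ independent of $r$ and $R$, and $C_R$ independent of $r$. We let $r\to0^+$ and then $R\to0^+$.
By \eqref{blow} and the admissibility of $V$, we get $\|U^0-P_r\|_{(r)}=o(\|U^0\|_{(r)})$. Hence
$P_r\ne0$ for small $r$, which forces $k\ge0$, and
$$\|U^0-P_r\|_{(r)}=o\big(\|P_r\|_{(r)}\big).$$

The norm $\|\cdot\|_{(1)}$ is finite on $\PP_k$, and $\|P\|_{(r)}=r^{-1/2}\|P\|_{(1)}$ for $P\in\PP_k$, by
homogeneity. We keep only the boundary term on the left, rescale, and put
$\kappa_r=r^k\|P_r\|_{(1)}$. We obtain
$$\bigg\|w^{(1)}\bigg(\frac{U^0(r^2t,rx,0)}{\kappa_r}-\frac{P_r(t,x,0)}{\|P_r\|_{(1)}}\bigg)
\bigg\|_{L^p_tL^q_x}\longrightarrow0.$$
The unit sphere of $\PP_k$ is compact, and its elements do not vanish identically on $y=0$. The weight
$w^{(1)}$ is bounded below on compact subsets of $\{t<0\}$. Therefore every sequence $r\to0^+$ has a
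subsequence along which $\kappa_r^{-1}u(r^2t,rx)$ converges in $L^1_{\rm loc}(\{t<0\})$ to a nonzero
homogeneous polynomial of degree $k$.

The same is true in the original coordinates, since the rescalings of the change of variables converge
in $C^1$ to an invertible linear map. Along such a subsequence, $c_r/\kappa_r$ has a positive limit and
$c_{2r}/c_r\to2^k$. Hence we may normalize by $c_r$, and $c_{2r}/c_r\to2^k$ as $r\to0^+$. As $c_r$ is
continuous and positive for small $r$, iteration gives $c_r=r^{k+o(1)}$.
\end{proof}

\section{Points of infinite order}\label{sec:infinite}

We now suppose that $N_k<\infty$ for all $k$, and we show that $u$ vanishes in the past. For $\rho>0$ let
$$\Sigma_\rho=\{(t,x,y):-2\rho^2<t<-\rho^2,~|x|<\rho,~\rho<y<2\rho\}.$$

\subsection{Decay}

\begin{lem}\label{lem:decay}
In the original coordinates there are $r_1,c,C>0$ such that
\begin{equation}\label{decay}
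\int_{Q_{r_1}}\exp\Big(\frac c{|t|^{1/2}}-\frac{C|x|^2}{|t|}\Big)|u|\,dz<\infty.
\end{equation}
Moreover, the average of $|U|$ over $\Sigma_\rho$ is $O(\rho^N)$ as $\rho\to0^+$, for every $N$.
\end{lem}

\begin{proof}
The change of variables in Section \ref{sec:finite} is bi-Lipschitz in $x$, so we may work in the
normalized coordinates. In any region where $|t|$ and $y^2$ are comparable to $\rho^2$ and
$|x|\le C\rho$, we have $w_k\ge c_k\rho^{-k}$. Thus the last assertion follows from the finiteness of all
the $N_k$.

Let $0\le\theta\le1$ be smooth, equal to $1$ on $[-1/2,0]$ and to $0$ on $(-\infty,-1]$. For $k\ge1$ put
$\theta_k(t)=\theta(\bar k^2t)$ and $U^k=\theta_kU^0$. Then $\|U^k\|_k\le N_k<\infty$, and $U^k$ is a
localized solution with data
$$\FF^k=\big(\e\cdot\nabla_xU^k+\theta_kF'+\theta_k'U^0,\;E\nabla_xU^k,\;\theta_k\chi g\big).$$
On the support of $U^k$ we have $|z|\le1$ and $|t|^{1/2}\le1/\bar k$. Hence
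$|t|^{1/2}\le|z|\le\vartheta_k$ there, and \eqref{small} gives
$$|t|^{1/2}|\e|\le\varepsilon_0\vartheta_k,\qquad\vartheta_k^{-1}|E|\le\varepsilon_0\vartheta_k.$$
On the supports of $F'$ and of $\theta_k'$ we have $w_k\le(Ck)^k$, with $C$ independent of $k$. By Theorem
\ref{thm:carleman} and H\"older's inequality,
$$\|U^k\|_k\le C_1[\FF^k]_k\le2C_1\varepsilon_0\|U^k\|_k+(Ck)^k,$$
where $C$ now depends on $u$ but not on $k$. Since $2C_1\varepsilon_0\le1/2$, we conclude that
$\|U^k\|_k\le2(Ck)^k$. The boundary term of this norm controls the integral below over
$|t|\le1/(2\bar k^2)$. On the remaining region $|t|^{-k/2}\le(Ck)^k$. Therefore
$$\int_{Q_{1/2}}|t|^{-k/2}e^{-|x|^2/(8|t|)}|u|\,dz\le(Ck)^k,\qquad k\ge1.$$
We multiply by $c^k/k!$ with $c$ small and sum over $k$. This gives \eqref{decay}.
\end{proof}

\subsection{The moment problem}

We return to the original coordinates. Besides the Gaussian bounds, we use two classical facts about
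the local operator $\HH$ with smooth coefficients.
\begin{enumerate}[(A)]
\item If $\HH v=0$ in $(-\tau,0]\times\R^n$ and $v(0,\cdot)$ vanishes to infinite order at a point, then
$v(0,\cdot)\equiv0$; see \cite{EFV}.
\item Suppose that $v$ is smooth in $[-\tau,0]\times\R^n$, that its derivatives of order at most two
belong to $L^\infty_tL^2_x$, and that $|\HH v|\le C(|v|+|\nabla v|)$. If $v(0,\cdot)\equiv0$, then
$v\equiv0$; see \cite{LM}.
\end{enumerate}

\begin{lem}\label{lem:moments}
The conclusions of Lemma \ref{lem:decay} imply that $u=0$ a.e. in $\{t<0\}$.
\end{lem}

\begin{proof}
\emph{Step 1. Integrability.} By \eqref{ext}, $U(z,y)$ is a constant multiple of
$y^{2s}\int J(z,y,z')u(z')\,dz'$, where
$$J(z,y,z')=\tau^{-1-s}e^{-y^2/(4\tau)}K(z,z'),\qquad\tau=t-t'>0,$$
and $J=0$ for $\tau\le0$. By the Gaussian bounds and interior regularity there is $c_0>0$ such that every
derivative $\partial$ of order $m$ in $(t,x,y)$ satisfies
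\begin{equation}\label{J}
|\partial J|\le C_m(1+\tau^{-m})\,\tau^{-1-s-n/2}e^{-2c_0(|x-x'|^2+y^2)/\tau}.
\end{equation}
Let $\Theta(z')=|t'|^{-1-s-n/2}e^{-c_0|x'|^2/|t'|}$. We claim that, for some $c_2>0$,
\begin{equation}\label{hardy}
\int_{\{t'<0\}}e^{c_2|t'|^{-1/2}}\Theta(z')|u(z')|\,dz'<\infty.
\end{equation}
Outside $Q_{r_1}$ we have $e^{c_2|t'|^{-1/2}}\Theta\le C|z'|^{-n-2-2s}$, and we use \eqref{tail}. Inside
$Q_{r_1}$, let $Y$ be the exponential in \eqref{decay}. If $0<\epsilon<1$ is small and $c_2=\epsilon c/2$,
then $e^{c_2|t'|^{-1/2}}\Theta\le CY^\epsilon\le C(1+Y)$. This proves \eqref{hardy}.

\emph{Step 2. The moments vanish.} Fix $N$. For $t'<0$, let $J_N(z,y,z')$ be the Taylor polynomial of $J$
of degree $N$ in $(t,x,y)$ at the origin. We claim that, for small $\rho$, $(z,y)\in\Sigma_\rho$ and
$t'<0$,
\begin{equation}\label{taylor}
|J-J_N|\le C\rho^{N+1}\big(1+|t'|^{-2N-2}\big)\Theta(z').
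\end{equation}
If $|t'|\ge4\rho^2$, then $|t'|/2\le\tau\le|t'|$ along the segment from the origin to $(z,y)$. So
\eqref{taylor} follows from \eqref{J} and Taylor's formula. If $|t'|<4\rho^2$, then \eqref{J} gives
$|J_N|\le C(1+|t'|^{-N})\Theta$. It also gives $|J|\le C\Theta$, because $y\ge\rho$ and $J=0$ unless
$|t'|>\rho^2$. Since $1\le C\rho^{N+1}|t'|^{-(N+1)/2}$ in this case, \eqref{taylor} holds again.

By \eqref{hardy} and \eqref{taylor}, the polynomial $\Pi(z,y)=\int_{\{t'<0\}}J_N(z,y,z')u(z')\,dz'$ is well
defined, and it differs from a constant multiple of $y^{-2s}U$ by $O(\rho^{N+1})$ on $\Sigma_\rho$. By
Lemma \ref{lem:decay}, the average of $|\Pi|$ over $\Sigma_\rho$ is $O(\rho^{N+1})$. Rescaling
$\Sigma_\rho$ to $\Sigma_1$ shows that the parabolically homogeneous parts of $\Pi$ of degree at most $N$
vanish. As $N$ is arbitrary, the coefficients of $x^\beta y^{2j}$ give
\begin{equation}\label{moments}
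\int_0^\infty\tau^{-1-s-j}g_\beta(\tau)\,d\tau=0,\qquad
g_\beta(\tau):=\int_{\R^n}\partial_x^\beta K(0,(-\tau,x'))\,u(-\tau,x')\,dx',
\end{equation}
for every $j\ge0$ and every multi-index $\beta$.

\emph{Step 3. The moments determine $g_\beta$.} Let $\varrho$ be the image of the measure
$\tau^{-1-s}g_\beta(\tau)\,d\tau$ under $\tau\mapsto\omega=\tau^{-1/2}$, extended evenly to $\R$. By
\eqref{J} and \eqref{hardy}, $\int e^{c_2|\omega|/2}\,d|\varrho|<\infty$. Thus the Fourier transform of
$\varrho$ is analytic in a strip around the real axis. The odd moments of $\varrho$ vanish by symmetry,
and the even ones vanish by \eqref{moments}. Hence $\varrho=0$. So, for a.e. $\tau>0$, $g_\beta(\tau)=0$
for all $\beta$.

\emph{Step 4. Conclusion.} Fix such a $\tau$ for which, in addition,
$(1+|x|)^{-n-2-2s}u(-\tau,\cdot)\in L^1(\R^n)$. By \eqref{tail}, almost every $\tau$ qualifies. The
function
$$v(z)=\int_{\R^n}K(z,(-\tau,x'))\,u(-\tau,x')\,dx'$$
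is a smooth solution to $\HH v=0$ for $t>-\tau$, and $\partial_x^\beta v(0,0)=g_\beta(\tau)=0$ for all
$\beta$. By (A), $v(0,\cdot)\equiv0$. On $[-\tau',0]$ with $\tau'<\tau$, the function $v$ and its
derivatives grow at most polynomially in $x$. Thus (B) applies to $(1+|x|^2)^{-M}v$ with $M$ large, and
$v=0$ for $-\tau<t\le0$. Letting $t\to-\tau$ we get $u(-\tau,\cdot)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If some $N_k$ is infinite, Lemma \ref{lem:finite} gives alternative (2). Otherwise Lemmas
\ref{lem:decay} and \ref{lem:moments} give alternative (1). The two alternatives clearly exclude each
other.
\end{proof}

\section{Unique continuation and the inverse problem}

We deduce Corollaries \ref{cor:ucp}, \ref{cor:elliptic} and \ref{cor:calderon} from Theorem
\ref{thm:main}.

\begin{proof}[Proof of Corollary \ref{cor:ucp}]
Vanishing to infinite order is incompatible with $c_r=r^{k+o(1)}$. This proves (1).

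For (2), let $Z=\{u=0\}$ and take $z_0\in\Omega$ with $t_0>t_*$. Then alternative (2) of Theorem
\ref{thm:main} holds at $z_0$. Every sequence of rescalings has a subsequence that converges a.e. in
$Q_1$ to a nonzero polynomial, and such a polynomial is nonzero a.e. Hence
$|Z\cap Q_r(z_0)|/|Q_r|\to0$. On the other hand, by the Lebesgue density theorem for parabolic balls,
this quotient tends to $1$ at almost every $z_0\in Z$. Therefore $|Z\cap\Omega\cap\{t>t_*\}|=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:elliptic}]
Take $b=n/(2s)$ if $n>2s$, and the given $b$ otherwise. Define $a,p,q$ by \eqref{exponents}. Then $V$ is
admissible at every point of $\R\times D$, and $W^{s,2}(\R^n)\subset L^q(\R^n)$. Thus
$f=L^su\in L^{q'}_{\rm loc}(D)$. Regarded as a function of $(t,x)$, $u$ satisfies \eqref{tail} and
$e^{-\tau\HH}u=e^{-\tau L}u$. So \eqref{ext} is the elliptic extension of $u$, which has finite energy
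and satisfies \eqref{weak} in $\R\times D$ \cite{CS,ST10}. If $u\not\equiv0$, then $t_*=-\infty$, and
Corollary \ref{cor:ucp} rules out both kinds of vanishing.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:calderon}]
We apply Corollary \ref{cor:ucp}(1) to $u_1-u_2$ in $(T',T)\times O$, with zero potential, and obtain
$u_1=u_2$ for $t<T$. Their extensions then agree for $t<T$. By \eqref{weak}, $(V_1-V_2)u_1=0$ a.e. in
$(0,T)\times D$. By Corollary \ref{cor:ucp}(2), $u_1\ne0$ a.e. in this set.
\end{proof}

\section{Sharpness}

The example of Theorem \ref{thm:sharp} is modeled on Stieltjes' log-normal solution to the moment
problem.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
For $\tau>0$ and $\sigma=\log\tau$, define
$$Y(\tau)=\frac1{i\sqrt\pi}\int_{\operatorname{Re}\lambda=0}e^{\lambda^2}
\big(1-e^{2\pi i(\lambda-s)}\big)\tau^\lambda\,d\lambda
=e^{-\sigma^2/4}\big(1-e^{\pi^2-i\pi\sigma-2\pi is}\big),$$
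and let $Y(\tau)=0$ for $\tau\le0$. Then $Y$ is smooth, it vanishes to infinite order at $0$, and
$|Y(\tau)|\ge e^{-\sigma^2/4}$ for $\tau>0$. Put $\tau_1=-t$, $\tau_2=|x|^2$ and $u_i=Y(\tau_i)$. These
functions and all their derivatives are bounded. By \cite{ST}, their extensions have Neumann data given
by the pointwise values of $H^su_i$. The convergence is bounded, because
$|e^{-\tau H}u_i-u_i|\le C\min\{1,\tau\}$. Hence they are solutions in the sense of Definition \ref{defn}.

On functions of $t$ alone $H^s$ is the Marchaud derivative, and on functions of $x$ alone it is
$(-\Delta)^s$ \cite{ST}. For $\operatorname{Re}\lambda=0$ and $\tau_i>0$, the classical formulas for
powers read $H^s\tau_i^\lambda=m_i(\lambda)\tau_i^{\lambda-s}$, where
$$m_1(\lambda)=\frac{\Gamma(s-\lambda)}{\Gamma(-\lambda)}
=\frac{\sin\pi\lambda}{\sin\pi(\lambda-s)}\cdot\frac{\Gamma(1+\lambda)}{\Gamma(1+\lambda-s)},\qquad
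m_2(\lambda)=4^s\frac{\Gamma(n/2+\lambda)}{\Gamma(n/2+\lambda-s)}\,m_1(\lambda).$$
The factor $1-e^{2\pi i(\lambda-s)}$ cancels the zeros of $\sin\pi(\lambda-s)$. So
$M_i(\lambda)=(1-e^{2\pi i(\lambda-s)})m_i(\lambda)$ is holomorphic for $\operatorname{Re}\lambda\ge0$,
where it satisfies $|M_i(\lambda)|\le C(1+|\lambda|)^{2s}e^{2\pi|\operatorname{Im}\lambda|}$. For
$0<\tau_i<1/2$ we use the Cauchy Integral Theorem to move the line of integration in
$$H^su_i=\frac1{i\sqrt\pi}\int_{\operatorname{Re}\lambda=0}e^{\lambda^2}M_i(\lambda)\,
\tau_i^{\lambda-s}\,d\lambda$$
to $\operatorname{Re}\lambda=\frac12|\log\tau_i|$. This gives
$$|H^su_i|\le C\Lambda(\tau_i),\qquad\Lambda(\tau):=\tau^{-s}|\log\tau|^{2s}e^{-(\log\tau)^2/4},$$
and proves the assertion about $u_2$. The function $\Lambda$ is increasing for small $\tau$, and
$|z|^2=\max\{\tau_1,\tau_2\}$. Therefore, in a small cylinder $Q_{r_0}$,
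$$|H^su|\le C\Lambda(|z|^2)\le C|z|^{-2s}\big|\log|z|\big|^{2s}|u|.$$
Finally, $|z|^{-\alpha_1-\alpha_2}\le|t|^{-\alpha_1/2}|x|^{-\alpha_2}$ for $\alpha_1,\alpha_2\ge0$. Hence
the potential $|z|^{-2s}|\log|z||^{2s}$ belongs to $L^a_tL^b_x(Q_{r_0})$ whenever
$\frac1a+\frac n{2b}>s$.
\end{proof}

\end{document}
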